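\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\L}{\mathbb{L}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ol}{\overline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rat}{rat}

\begin{document}
\title{Realization of Degenerations of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A degenerating family of rational maps with finitely many marked points determines a dynamical system on a metrized tree of spheres. In every degree, and apart from a Latt\`es exception, we characterize the systems that arise in this way. The only condition is the existence of a twisted vector field on the part of the tree where the dynamics has finite order. With the same exception, this describes all possible limits of iterates at the boundary of the moduli space of rational maps.
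\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\rat_d$ be the moduli space of complex rational maps of degree $d\ge 2$ and let $\ol{\rat}_d$ be its GIT compactification \cite{Si}. The iterate maps $\Phi_n:[f]\mapsto[f^n]$ do not extend continuously to $\ol{\rat}_d$. Their limiting values are recorded by the closure
$$\Gamma_n\subset\ol{\rat}_d\times\ol{\rat}_{d^2}\times\cdots\times\ol{\rat}_{d^n}$$
of the set of tuples $([f],[f^2],\dots,[f^n])$. DeMarco \cite{DeM} described $\Gamma_n$ for $d=2$. In every degree, Kiwi and Nie \cite{KN} found the points of $\ol{\rat}_d$ over which $\Gamma_n$ has a nontrivial fiber. Their proof builds, case by case, holomorphic families with a prescribed action on a finite subtree of the Berkovich projective line.

To describe the fibers themselves, one has to know which actions on finite trees occur in degree $d$. The same question underlies the study of rescaling limits \cite{Ki15} and of critical orbit relations near infinity. Our main result answers it, with a Latt\`es exception like the one in Thurston's theorem.

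\medskip
Precise definitions are given in Sections~\ref{s:prelim} and~\ref{s:locus}. Briefly, a \emph{system} is a degree $d$ branched cover $F:T_Y\to T_Z$ between marked trees of spheres which share a subtree $T$. Each node has a length and a phase; together they prescribe the leading term of its smoothing $xy=t^\ell$. The marked points may satisfy any orbit relations. A system is \emph{realizable} if it is induced by a family $f_t$ of degree $d$ in which these relations hold exactly.

The \emph{finite order locus} $D\subset T$ is made of periodic spheres whose return map has finite order. A \emph{drift} is a collection of meromorphic vector fields on these spheres whose leading terms match at the nodes. It is a candidate for the leading term of $f_t^q-\id$, and its existence is an interpolation problem on finitely many spheres. A system is \emph{saturated} if, along $D$, the directions of $T$ are invariant and include all directions containing critical points.

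\begin{introtheorem}\label{main}
Let $\cF$ be a system of degree $d\ge2$ which is not Latt\`es.
\begin{enumerate}
\item If $\cF$ is saturated, then it is realizable if and only if it carries a drift. In particular, $\cF$ is realizable whenever its finite order locus is empty.
\item In general, $\cF$ is realizable if and only if it has a saturated extension which is not Latt\`es and carries a drift.
\end{enumerate}
After replacing $t$ by a power, the realization can be chosen to be a holomorphic family over a punctured disk, meromorphic at $t=0$.
\end{introtheorem}

An extension is obtained by adding marked points, and Lemma~\ref{saturation} bounds the number required. The Latt\`es hypothesis cannot be dropped (Example~\ref{ex:lattes}). We do not decide which Latt\`es systems are realizable.

Forgetting lengths and phases, we obtain a dynamical system between trees of spheres in the sense of Arfeux \cite{A1,A2}. We call it a \emph{bare system}. A \emph{plumbing} of a bare system is a choice of lengths and phases which turns it into a system. It amounts to a positive solution of finitely many linear equations and a solution of finitely many monomial equations.

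\begin{introtheorem}\label{bare}
Let $\cF_0$ be a bare system with no Latt\`es plumbing. Then $\cF_0$ is a limit of dynamically marked rational maps if and only if one of its plumbings satisfies the condition in Theorem~\ref{main}(2). If no cycle of spheres of $\cF_0$ has a return map of finite order, then $\cF_0$ is such a limit if and only if it admits a plumbing.
\end{introtheorem}

If the first $j$ iterates of a rational point $u\in T$ lie in $T$, the depth formulas of \cite{KN} assign to $(\cF,u)$ an explicit, possibly degenerate, map $\cF^j_u$ of degree $d^j$; see Section~\ref{s:proofs}.

\begin{introtheorem}\label{iterates}
Let $d,n\ge2$. Every point of $\Gamma_n$ has the form $([\cF^1_{u_1}],\dots,[\cF^n_{u_n}])$, where $\cF$ is a saturated system of degree $d$ with a drift and each $\cF^j_{u_j}$ is semistable. Conversely, every tuple of this form with $\cF$ not Latt\`es lies in $\Gamma_n$.
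\end{introtheorem}

Realization results were known for special classes of maps. Quadratic maps are treated by DeMarco \cite{DeM} and Kiwi \cite{Ki14}. DeMarco and McMullen \cite{DM} characterized the trees of polynomials, and cycles of type II points of polynomials are realized in \cite{TII}. Luo \cite{Luo} realized postcritically finite hyperbolic tree mapping schemes. For general bare systems, Arfeux \cite{A1} found two necessary conditions and an example which is not a limit. The linear equations on lengths belong to Ramadas' tropical form of Thurston's theory \cite{Ra}, and Ramadas and Silversmith \cite{RS} computed local equations at infinity for particular critical orbit relations. Gotou \cite{Go} describes by decorated trees a compactification which records the rescaling limits of period one. To our knowledge, no sufficient condition for general systems was available.

\medskip
A cover of trees of spheres can always be smoothed \cite{HM}. The difficulty is to make the smoothed source and target agree. We achieve this order by order in $t$. The obstruction is dual to a space of quadratic differentials on a nodal curve that are invariant under push forward. We show that this space vanishes by the mass comparison of Thurston \cite{DH}, treating poles at parabolic points as Epstein does \cite{Ep}. Our differentials have infinite mass at the nodes, but the compatibility of lengths and phases makes the divergent contributions cancel.

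Spheres of finite order do carry invariant differentials, so this argument alone fails on $D$. The role of the drift is to make source and target agree to higher order along $D$. The obstruction then lies in a twisted sheaf, for which vanishing holds. The notion of drift is modeled on the twisted differentials of \cite{BCGGM} and is related to the iterative logarithm of Rivera-Letelier \cite{RL}.

\medskip
The plan of the paper is the following.

Section~\ref{s:prelim} defines systems and their realizations.

Section~\ref{s:locus} studies the finite order locus and proves that the conditions in Theorem~\ref{main} are necessary.

Section~\ref{s:construction} contains the main construction, which proves that they are sufficient.

Section~\ref{s:consequences} completes the proofs of the three theorems and gives examples.

\section{Preliminaries}\label{s:prelim}

We introduce plumbed trees in Section~\ref{s:trees}, systems in Section~\ref{s:systems}, and the Latt\`es exception in Section~\ref{s:lattes}. Throughout, $\L$ is the completion of the field of Puiseux series in $t$ and $\mathbf{P}^1$ is the Berkovich projective line over $\L$; see \cite{BR}.

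\subsection{Plumbed trees}\label{s:trees}
Let $A$ be a finite set with at least three elements. A \emph{tree of spheres} marked by $A$ is a connected nodal curve $C$ of arithmetic genus zero with an injection of $A$ into its smooth part. We require that each component contain at least two \emph{special points}, that is, nodes or marked points.

A \emph{plumbing} assigns to each node a \emph{length} $\ell\in\Q_{>0}$ and a \emph{phase}, which is a nonzero element of the tensor product of the cotangent lines of the two branches. Local coordinates $x,y$ on these branches, centered at the node, are \emph{adapted} if $dx\otimes dy$ is the phase.

We represent these data by a metric tree $T$, called a \emph{plumbed tree}. It has a vertex $u$ for each component $C_u$, an edge of length $\ell$ for each node, and an infinite leg for each marked point. The special points of $C_u$ are the \emph{directions} of $T$ at $u$. If there are at least three, $u$ is a \emph{branch point}.

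The point at distance $s$ from $u$ on an edge or leg is made into a vertex by inserting a sphere with coordinate $w$, thought of as $x/t^s$. The pairs $(x,1/w)$ and, on an edge, $(w,y)$ are declared adapted. Thus every point $u\in T$ carries a sphere $C_u$. We identify plumbed trees that differ by subdivision, and we only use rational points as vertices. Any three or more legs span a plumbed subtree.

Suppose that the lengths are integers. A \emph{smoothing} of $C$ is a proper flat holomorphic family over a disk, with marked sections and central fiber $C$, given near each node by $xy=t^\ell$, where $x,y$ restrict to adapted coordinates. A choice of adapted coordinates defines a \emph{standard smoothing}: glue these local models to the product family over the complement of the nodes. Subdivision corresponds to blowing up a smoothing. Passing to a subtree corresponds to forgetting sections and contracting components, and commutes with base change \cite{Kn}.

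An injection $A\to\P^1(\L)$ also determines a plumbed tree. It is the convex hull of $A$ in $\mathbf{P}^1$, and at a type II point $u$ the sphere $C_u$ is the space of tangent directions. Two injections give the same plumbed tree exactly when corresponding cross ratios have the same leading terms. Indeed, the orders of the cross ratios give the metric tree and their limits give the spheres. The phase of an edge is then given by the leading coefficient of a cross ratio of two pairs separated by just that edge.

\subsection{Systems}\label{s:systems}
A \emph{portrait} of degree $d$ is a map $F:Y\to Z$ of finite sets with weights $\deg y\ge1$ such that
$$\sum_{F(y)=z}\deg y=d\quad\text{for all }z\in Z,\qquad \sum_{y\in Y}(\deg y-1)=2d-2.$$
Points of weight greater than one are \emph{critical}. We also fix a set $X$ with at least three elements, regarded as a subset of both $Y$ and $Z$.

Let $T_Y$ and $T_Z$ be plumbed trees marked by $Y$ and $Z$. A \emph{cover} $F:T_Y\to T_Z$ is, after subdivision, a finite map $C_Y\to C_Z$ of degree $d$ with the following properties.
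\begin{itemize}
\item It induces the portrait, with local degrees $\deg y$, and is unramified away from the special points.
\item The nodes of $C_Y$ are exactly the preimages of the nodes of $C_Z$.
\item If the node $e'$ maps to $e$, then $\ell_e=m\ell_{e'}$ for an integer $m=m_{e'}$, and adapted coordinates $(x,y)$ at $e$ pull back to $(x'^m,y'^m)$ with $(x',y')$ adapted.
\end{itemize}
We obtain a map $F$ of metric trees and maps $F_u:C_u\to C_{F(u)}$. By the last property, a standard smoothing of $C_Z$ lifts to a standard smoothing of $C_Y$. In general, a \emph{smoothing of the cover} is a pair of smoothings together with a holomorphic extension of $F$ which induces the portrait on every fiber.

\begin{definition}
A \emph{system} $\cF$ is a cover for which the subtrees of $T_Y$ and $T_Z$ spanned by $X$ are isomorphic as marked plumbed trees. The isomorphism is unique, and we denote both subtrees by $T$.

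A \emph{realization} of $\cF$ is a map $f\in\L(z)$ of degree $d$ together with injections of $Y$ and $Z$ into $\P^1(\L)$. These must agree on $X$, have plumbed trees $T_Y$ and $T_Z$, and be such that $f$ induces the portrait.
\end{definition}

Concretely, a bare system is a cover of stable curves, without lengths or phases, whose source and target have the same stabilization with respect to $X$. A plumbing of it must give each edge of $T$ the same total length, and the same product of phases, in $T_Y$ and in $T_Z$.

If three points of $Z$ are normalized to be $0,1,\infty$, then a map inducing the portrait is a product of cross ratios of the variable with points of $Y$. Hence the cover it induces depends only on $T_Y$. In particular, for a realization, $F$ is the action of $f$ on $\mathbf{P}^1$ and the $F_u$ are its tangent maps.

An \emph{extension} of $\cF$ is a system with larger sets $X,Y,Z$ from which $\cF$ is recovered by passing to the subtrees spanned by the original points. A realization of an extension restricts to a realization of $\cF$.

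As long as the orbit of $u$ stays in $T$ we may iterate, and we write $F_u^j:C_u\to C_{F^j(u)}$. Periodic points of $F$ are always understood to have their orbit in $T$.

\subsection{Latt\`es systems}\label{s:lattes}
\begin{definition}\label{def:lattes}
A system is \emph{Latt\`es} if there is a cycle $(S_j)_{j\in\mathbb{Z}/p}$ of compact subtrees of $T$, with $F(S_j)=S_{j+1}$, whose spheres carry meromorphic quadratic differentials $\varphi_u$ such that:
\begin{enumerate}
\item on each $S_j$ they have no zeros, have double poles at the directions of $S_j$, and have exactly four other poles, which are simple and lie at directions of $T$;
\item $F_u^*\varphi_{F(u)}=\delta_j\varphi_u$ for $u\in S_j$, where the $\delta_j$ are positive integers with $\prod\delta_j\ge2$.
\end{enumerate}
\end{definition}

If $S_0$ is a point, its return map is a flexible Latt\`es map. Otherwise $S_0$ is a segment and we have a nodal degeneration of such a map. In both cases each $S_j$ is spanned by branch points of $T$.

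\section{The finite order locus}\label{s:locus}

In this section we isolate the part of $T$ that can obstruct realization. We show that a realizable system becomes saturated after adding marked points, and that it then carries a drift.

\subsection{Saturated systems}
A periodic point $u\in T$ has \emph{finite order} if its return map on $C_u$ has finite order.

\begin{definition}
The \emph{finite order locus} $D$ is the union of those connected components of the set of points of finite order which contain a point whose orbit consists of branch points of $T$. The system is \emph{saturated} if for every $u\in D$:
\begin{enumerate}
\item[(S1)] $F_u$ maps the directions of $T$ at $u$ bijectively onto those at $F(u)$;
\item[(S2)] no component of $T_Y\setminus T$ attached at $u$ contains a critical marked point.
\end{enumerate}
\end{definition}

Note that $D$ has finitely many components and that $F:D\to D$ is a bijection.

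\begin{lemma}\label{structure}
Suppose that $\cF$ is saturated. Then $D$ is open in $T$, its boundary is a finite set of rational points, and there is $q\ge1$ such that:
\begin{enumerate}
\item $F^q$ fixes $\ol D$ pointwise and $F^q_u=\id$ for $u\in D$;
\item for $v\in\partial D$, at each direction pointing into $D$ we have $F_v^q(x)=x+ax^{k+1}+\cdots$ with $a\ne0$ and $k\ge1$;
\item each component of $T_Y\setminus T$ attached at a point of $D$ is mapped with degree one onto a component of $T_Z\setminus T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $q$ such that each component of $D$ contains a fixed point $u$ of $F^q$ with $F_u^q=\id$. By (S1), short segments of $T$ at such a point stay in $T$ and are fixed by $F^q$. On their spheres $F^q$ is multiplication by the derivative of $F_u^q$, so it is the identity. Hence these points form an open subset of $T$.

Let $v$ be a boundary point of this subset. It is fixed by $F^q$, and $F_v^q$ has multiplier $1$ in the directions pointing into the subset. If $F_v^q$ had finite order, it would be the identity and $v$ would belong to the subset. So $v\notin D$, the subset is all of $D$, and (1) and (2) follow. The orbit of $v$ contains a branch point of $T_Y$, since otherwise $F_v^q$ would be linear. Thus $v$ is rational.

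In a smoothing of the cover, a component as in (3) becomes a disk without critical points whose boundary is mapped injectively. By the Riemann--Hurwitz formula the disk is mapped injectively. By (S1), its image lies in a direction which is not in $T$.
\end{proof}

\begin{lemma}\label{saturation}
If $f$ realizes $\cF$, then $f$ realizes a saturated extension of $\cF$, which is Latt\`es only if $\cF$ is. If $D$ has $r$ branch points and $F^q$ is the identity on their spheres, it suffices to add $qr(\#X+2d-2)$ points to $X$.
\end{lemma}

\begin{proof}
Let $I\subset\mathbf{P}^1$ be the set of points $u$ of type II or III where $|f^q(z)-z|_u<\operatorname{diam}(u)$. At a type II point this means that $f^q$ fixes $u$ with identity tangent map. The set $I$ is invariant under $f$. Both sides of the inequality are continuous and piecewise monomial along segments. So a path leaves $I$ at a type II point fixed by $f^q$, where the tangent map has a fixed point of multiplier $1$ and is not the identity.

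Let $I_1,I_2,\dots$ be the components of $I$ meeting the finite order cycles of branch points of $T$. There are at most $r$ of them, and $f$ permutes them. For each $j$ and each point $a$ which is critical or lies in $X$, take the point where the path from $I_j$ to $a$ leaves $I_j$; this may be $a$ itself. Let $B$ be the union of the orbits of these points. Then $\#B\le qr(\#X+2d-2)$.

Form $X'$ by adding to $X$ the classical points of $B$ and, for each type II point $b\in B$, one classical point in a direction at $b$ that meets neither $X$ nor any $I_j$. Put $Z'=Z\cup X'\cup f(X')$ and $Y'=f^{-1}(Z')$, and let $T'$ be the hull of $X'$.

Since every $I_i$ meets $T$, all points of $X'$ retract to $\ol{I_j}$ at points of $B$. Hence $T'\cap\ol{I_j}$ is the hull of $B\cap\ol{I_j}$. Moreover, at a branch point of $T'$ outside $\bigcup\ol{I_j}$, the trees $T$ and $T'$ have the same directions. Therefore the new finite order locus is $T'\cap\bigcup I_j$. It satisfies (S1) because $B$ is invariant, and (S2) because the critical points retract to $B$.

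Finally, a cycle as in Definition~\ref{def:lattes} avoids $\bigcup\ol{I_j}$. Indeed, a map with a fixed point of multiplier $1$ cannot multiply a nonzero meromorphic differential by a constant other than $1$. So such a cycle is spanned by branch points of $T$ and has its poles at directions of $T$.
\end{proof}

\subsection{Drifts}
Let $\cF$ be saturated and let $q$ be as in Lemma~\ref{structure}.

\begin{definition}\label{def:drift}
A \emph{drift} consists of a vertex set for $T$, which contains $\partial D$ and meets $\ol D$ in an $F$-invariant set, and of the following data. Each vertex $u\in D$ has a number $\nu_u\in\Q_{>0}$ and a nonzero meromorphic vector field $\xi_u$ on $C_u$. We put $\nu_u=0$ at the other vertices, and require:
\begin{enumerate}
\item[(D1)] $\xi_u$ is holomorphic away from the nodes of $T$ and vanishes at the points of $X$ on $C_u$.
\item[(D2)] $\nu_{F(u)}=\nu_u$ and $(F_u)_*\xi_u=\xi_{F(u)}$.
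\item[(D3)] For each edge from $u$ to $v$ with interior in $D$, the slope $k=(\nu_v-\nu_u)/\ell$ is an integer, and in adapted coordinates
$$\xi_u=(ax^{1+k}+\cdots)\,\partial_x,\qquad \xi_v=-(ay^{1-k}+\cdots)\,\partial_y$$
for some $a\ne0$. If $u\in\partial D$, we read $(F_u^q(x)-x)\,\partial_x$ in place of $\xi_u$.
\end{enumerate}
\end{definition}

Condition (D3) says that $t^{\nu_u}\xi_u$ and $t^{\nu_v}\xi_v$ have the same leading term when $xy=t^\ell$. Replacing $q$ by a multiple only rescales a drift. A drift also extends to any finer invariant subdivision: at distance $s$ from $u$, in a direction where $\xi_u=(ax^{1+k}+\cdots)\partial_x$, take $\nu=\nu_u+ks$ and $\xi=aw^{1+k}\partial_w$.

\begin{proposition}\label{necessity}
A realizable saturated system carries a drift.
\end{proposition}

\begin{proof}
Let $f$ be a realization and let $u\in D$ be rational. In a coordinate $z$ for which $u$ is the Gauss point, write
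$$f^q(z)-z=t^{\nu_u}h(z),$$
where $h$ has a finite nonzero reduction $\tilde h$. Then $\nu_u>0$, and we set $\xi_u=\tilde h\,\partial_z$. The first order Taylor formula shows that $\nu_u$ and $\xi_u$ do not depend on $z$. Applied to $f\circ f^q=f^q\circ f$, it gives (D2).

By Lemma~\ref{structure}, $f^q$ maps each residue disk at $u$ which is not a direction of $T$ to itself. Placing $z=\infty$ at a point of $X$, we see that $h$ has no pole in such a disk, so $\xi_u$ is holomorphic at the corresponding point. If a leg is eventually contained in $D$, its marked point is fixed by $f^q$. Take the last vertex $u$ on the leg so far out that $h$ has no pole in the disk beyond it, with $z=\infty$ at another point of $X$. Then $\xi_u$ vanishes at the marked point. This gives (D1).

Subdivide $\ol D$ invariantly so that $f^q$ has no fixed point in the annulus of any edge. Given an edge from $u$ to $v$, let $x$ be a coordinate on $\P^1$ for which $u$ is the Gauss point, with pole and zero at points of $X$ beyond $u$ and $v$ respectively. Since $f^q$ preserves the annulus, $f^q(x)/x-1$ has no zeros or poles there. Its Laurent series therefore has a single dominant term, with leading part $a\,t^{\nu_u}x^k$. Reducing at the two ends gives (D3), also when $u\in\partial D$.
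\end{proof}

\section{Construction of realizations}\label{s:construction}

This section proves the converse of Proposition~\ref{necessity}.

\begin{theorem}\label{sufficiency}
Let $\cF$ be a saturated system which carries a drift and is not Latt\`es. Then $\cF$ has a realization whose coefficients are convergent Laurent series in a root of $t$.
\end{theorem}

\subsection{General strategy}
A smoothing of the cover gives two smoothings of $T$, one from the source and one from the target. We measure their agreement by a positive integer, the precision. In Section~\ref{s:first} we use the drift to reach precision $1$. In Section~\ref{s:vanishing} we prove a vanishing result for invariant quadratic differentials. In Section~\ref{s:improve} it allows us to raise the precision indefinitely, and an approximation theorem then gives an exact solution.

\subsection{Notation}
Choose a vertex set $V_Z$ for $T_Z$ containing the vertices of the drift, such that $V_Z\cap\ol D$ is $F$-invariant and no iterate of $F$ reverses an edge in $\ol D$. Put $V_Y=F^{-1}(V_Z)$, and let $C_Y$ and $C_Z$ be the corresponding curves. Let $C$ be the curve of $T$ with vertex set $T\cap(V_Y\cup V_Z)$. The three vertex sets agree on $\ol D$. We extend the drift to them. Replacing $t$ by a power, we assume that all lengths and all $\nu_u$ are integers.

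Let $C_D\subset C$ be the union of the components $C_u$ with $u\in D$. A node of $C$ is \emph{inner}, \emph{boundary} or \emph{outer} according as two, one or none of its branches lie in $C_D$. At a boundary node, $x$ always denotes the coordinate on the side of $\partial D$, and $a,k$ are as in Lemma~\ref{structure}(2).

Given a smoothing of the cover, let $\cC'$ and $\cC$ be the smoothings of $C$ induced by the source and the target. A \emph{local isomorphism} is an isomorphism over the $t$-disk between neighborhoods in $\cC'$ and $\cC$ of an open subset of $C$, which is the identity on $C$ and preserves the marked sections.

\begin{definition}
The smoothing has \emph{precision $n\ge1$} if there are local isomorphisms $\iota_\alpha$ over an open cover of $C$, whose overlaps contain no special points, such that on overlaps in $C_u$
$$\iota_\alpha\circ\iota_\beta^{-1}(z)=z+O(t^{\,n+\nu_u}).$$
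\end{definition}

Let $\Theta$ be the sheaf of vertical vector fields on $\cC$ which vanish along the marked sections and vanish to order at least $\nu_u$ along each $C_u$. It is a line bundle. At a node with slope $k\ge0$ from $u$, it is generated by
$$t^{\nu_u}x^k(x\partial_x-y\partial_y).$$
Put $\Theta_0=\Theta|_C$. Conditions (D1) and (D3) say that the fields $t^{\nu_u}\xi_u$ define a section $\xi$ of $\Theta_0$ over $C_D$ which does not vanish at any inner or boundary node.

By Serre duality, the dual of $H^1(C,\Theta_0)$ is
$$Q=H^0(C,\omega_C\otimes\Theta_0^{-1}).$$
On a component $C_u$ with $u\notin D$, an element $\varphi\in Q$ is a meromorphic quadratic differential $\varphi_u$. Its only possible poles are:
\begin{itemize}
\item simple poles at marked points;
\item poles of order at most $2$ at outer nodes, with equal coefficients of $dx^2/x^2$ and $dy^2/y^2$;
\item poles of order at most $k+2$ at boundary nodes.
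\end{itemize}
On an edge outside $D$ we denote this common coefficient by $c$, and we put $\varphi_u=c\,dw^2/w^2$ at its interior points. We put $\varphi_u=0$ on legs and off $T$. For $u\in V_Z\setminus D$, all preimages of $u$ lie outside $D$, and we define
$$(F_*\varphi)_u=\sum_{F(v)=u}(F_v)_*\varphi_v .$$

\subsection{The first approximation}\label{s:first}

\begin{lemma}\label{coordinates}
There are adapted coordinates $(x_e,y_e)$ at the inner and boundary nodes $e$, and roots of unity $\zeta_e$, such that
$$x_{F(e)}\circ F=\zeta_e\hat x_e,\qquad y_{F(e)}\circ F=\zeta_e^{-1}y_e.$$
Here $\hat x_e=x_e$ at an inner node, and $\hat x_e=x_e\big(1+\frac aq x_e^k+O(x_e^{k+1})\big)$ at a boundary node.
\end{lemma}

\begin{proof}
On the $x$-branch of a boundary node we work modulo $x^{k+2}$. There the field $\eta=ax^{k+1}\partial_x$ is independent of the coordinate. It is invariant under $F$, because $F$ commutes with $F^q$. Put $R=F\circ\exp(-\eta/q)$ on these branches, and $R=F$ on the branches in $C_D$. Then $R^q=\id$. Also $R$ preserves phases, since it has the same linear part as $F$.

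If $e$ has period $r$, then $R^r$ has finite order and can be linearized on both branches by averaging. Scale the linearizing coordinates so that they are adapted, and transport them by $R$ along the orbit of $e$. The two multipliers of $R^r$ are reciprocal because the phase is preserved. The formulas follow from $F=R\circ\exp(\eta/q)$.
\end{proof}

\begin{lemma}\label{first}
There is a smoothing of the cover with precision $1$.
\end{lemma}

\begin{proof}
Take a standard smoothing of $C_Z$ and lift it to $C_Y$. At inner and boundary nodes use the coordinates of Lemma~\ref{coordinates}. On the components of $T_Z\setminus T$ attached to $D$, including the attaching nodes, use M\"obius coordinates. By Lemma~\ref{structure}(3), the lifted coordinates on the components of $T_Y\setminus T$ attached to $D$ are also M\"obius.

Plumbing a sphere with M\"obius coordinates and then contracting it does not change a family. Hence, near $C_D$, the family $\cC$ is the standard smoothing $xy=t^\ell$, and $\cC'$ is the standard smoothing $\hat xy=t^\ell$. They coincide except at the boundary nodes.

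Cover $C_D$, away from the boundary nodes, by small open sets. On each of them lift $\xi$ to a section $\tilde\xi$ of $\Theta$ and take $\iota=\exp(-\tilde\xi/q)$. Away from the nodes of $C_u$ this gives
\begin{equation}\label{e:iota}
\iota=\id-t^{\nu_u}\xi_u/q+O(t^{\nu_u+1}).
\end{equation}

At a boundary node of $C_u\subset C_D$ we have $\nu_u=k\ell$. The map $(x,y)\mapsto(x,y\hat x/x)$ is a local isomorphism from $\{\hat xy=t^\ell\}$ to $\{xy=t^\ell\}$. On the $y$-branch, away from the node, it reads
$$y\mapsto y+\tfrac aq\,t^{\nu_u}y^{1-k}+O(t^{\nu_u+1}).$$
By (D3) we have $-\xi_u/q=\big(\frac aq y^{1-k}+y^{2-k}h(y)\big)\partial_y$ with $h$ holomorphic. Compose our map with the time one flow of $x^ky\,h(y)(y\partial_y-x\partial_x)$. This field vanishes on $C$ because $k\ge1$. The result is a local isomorphism satisfying \eqref{e:iota}.

It remains to find any local isomorphisms at the other points of $C$, since $\nu_u=0$ there. This is clear at smooth points. At an outer node, the two smoothings have the same length and phase. Their coordinates are related on $C$ by $x'=x\alpha(x)$ and $y'=y\beta(y)$, with $\alpha(0)\beta(0)=1$. So we may take $(x',y')=(xU,y/U)$, where $U=\alpha(x)\beta(0)/\beta(y)$.
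\end{proof}

\subsection{Invariant quadratic differentials}\label{s:vanishing}

\begin{proposition}\label{vanishing}
If $\varphi\in Q$ satisfies $(F_*\varphi)_u=\varphi_u$ for all $u\in V_Z\cap(T\setminus D)$, then $\varphi=0$.
\end{proposition}

We fix such a $\varphi$ and prove the proposition after three lemmas. The first controls the double poles, the second shows that $\varphi$ vanishes on $C_D$, and the third shows that no cancellation occurs in $F_*\varphi$.

\begin{lemma}\label{edges}
Let $e'$ be an edge of $T_Y$ outside $D$. If $F(e')\not\subset T\setminus D$, then $c_{e'}=0$.
\end{lemma}

\begin{proof}
The push forward of $dx^2/x^2$ under $x\mapsto x^m$ is $\frac1m\,dx^2/x^2$. So for each edge $e$ of $T_Z$ in $T\setminus D$ we have $c_e=\sum_{F(e')=e}c_{e'}/m_{e'}$. As $\ell_e=m_{e'}\ell_{e'}$,
$$\int_{T\setminus D}|c|=\sum_e|c_e|\ell_e\le\sum_{F(e')\subset T\setminus D}|c_{e'}|\ell_{e'}\le\int_{T\setminus D}|c|.$$
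Equality in the last step is the assertion.
\end{proof}

\begin{lemma}\label{parabolic}
The poles of $\varphi$ at boundary nodes have order at most $k+1$, and $\varphi$ vanishes on $C_D$.
\end{lemma}

\begin{proof}
Consider a direction at $v\in\partial D$ pointing into $D$. Exactly one of its preimage directions points into $D$. At the other preimages $\varphi$ has at most simple poles, by Lemma~\ref{edges}. Going around the cycle, we find that $(F_v^q)^*\varphi_v-\varphi_v$ has at most a simple pole at our direction. On the other hand, if $\varphi_v=(bx^{-k-2}+\cdots)\,dx^2$, then
$$(F_v^q)^*\varphi_v-\varphi_v=\big(kab\,x^{-2}+O(x^{-1})\big)\,dx^2 .$$
Hence $b=0$. That is, the section $\varphi$ vanishes at every boundary node.

The product $\varphi\xi$ is thus a section of $\omega_C|_{C_D}$ with no residues at the boundary nodes, so it is a section of $\omega_{C_D}$. Each connected component of $C_D$ has genus zero, hence $\varphi\xi=0$. Since no $\xi_u$ is zero, $\varphi$ vanishes on $C_D$.
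\end{proof}

\begin{lemma}\label{mass}
If $\varphi_v\ne0$, then $F(v)\in T\setminus D$ and $F_v^*\varphi_{F(v)}=\kappa_v\varphi_v$ for a constant $\kappa_v>0$.
\end{lemma}

\begin{proof}
Choose adapted coordinates on $C_Z$, using Lemma~\ref{coordinates} at the boundary nodes, and lift them to $C_Y$. For small $\tau>0$, remove the disk $|x|<\tau^{\ell/2}$ from each branch of each node of $C_Y$ and $C_Z$. Discard the components with vertex in $D$. Call the remaining sets $\Omega_Y$ and $\Omega_Z$, and put
$$\Delta(\tau)=\int_{\Omega_Y}|\varphi|-\int_{\Omega_Z}|\varphi|.$$

We claim that $\Delta(\tau)\to0$ as $\tau\to0$. Both integrals measure the same differential on $T\setminus D$. They differ in the subdivision, in the adapted coordinates, and in disks around points where $\varphi$ is integrable. These last disks contribute $o(1)$.

At an outer node we have $|\varphi|=|c||x|^{-2}+O(|x|^{-1})$. A change of adapted coordinates has linear part $(\lambda x,\lambda^{-1}y)$. It changes the integrals on the two branches by opposite amounts $\pm2\pi|c|\log|\lambda|$, up to $o(1)$. Inserting a vertex in an edge of length $\ell$ lowers the total on the two old branches by $\pi|c|\ell\log(1/\tau)+o(1)$. It also adds a cylinder of mass $\pi|c|\ell\log(1/\tau)$.

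At a boundary node, the two removed disks are $|x|<\epsilon$ and $|\hat x|<\epsilon$, where $\epsilon=\tau^{\ell/2}$. Their symmetric difference has area $O(\epsilon^{k+2})$, and on it $|\varphi|=O(\epsilon^{-k-1})$ by Lemma~\ref{parabolic}. This proves the claim.

The disks removed from $C_Y$ are exactly the preimages of those removed from $C_Z$. Therefore
$$\Delta(\tau)=\sum_{F(v)\notin T\setminus D}\ \int_{\Omega_Y\cap C_v}|\varphi|\;+\sum_{u\in V_Z\cap(T\setminus D)}\ \int_{\Omega_Z\cap C_u}\big(F_*|\varphi|-|F_*\varphi|\big).$$
The integrands are nonnegative and the domains increase as $\tau\to0$. So all integrands vanish.

Thus, if $v\in V_Y$ and $\varphi_v\neq0$, then $F(v)\in T\setminus D$ and the triangle inequality for $F_*\varphi$ is an equality. The meromorphic function $F_v^*\varphi_{F(v)}/\varphi_v$ is then positive almost everywhere, hence constant. Comparing leading terms gives the same relation along each edge at $v$ with $c\ne0$, with the same constant.
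\end{proof}

\begin{proof}[Proof of Proposition~\ref{vanishing}]
Suppose that $S=\{u\in T\setminus D:\varphi_u\ne0\}$ is not empty. It is a finite union of compact subtrees. We have $F(S)\subset S$ by Lemma~\ref{mass}, and $F(S)\supset S$ by invariance. Hence $F$ permutes the components of $S$. Let $(S_j)_{j\in\mathbb{Z}/p}$ be a cycle of components.

The constant $\kappa_v$ takes a single value $\delta_j$ on $S_j$. For $u\in S_{j+1}$, the identity $\varphi_u=\sum(F_v)_*\varphi_v$ gives
$$\delta_j=\sum_{v\in S_j,\ F(v)=u}\deg F_v .$$

Assume first that $\prod\delta_j\ge2$. At a point of $\partial D$ an iterate has a fixed direction of multiplier $1$, so no such point lies in the cycle. Hence the double poles of $\varphi$ on $S_j$ are the directions of $S_j$, and its other poles are simple. The number of zeros of $\varphi$ on $S_j$, counted with multiplicity, is at least $\delta_j$ times the number on $S_{j+1}$. So there are no zeros. A quadratic differential on a sphere has degree $-4$, and each edge of $S_j$ accounts for two double poles. Thus $S_j$ carries exactly four simple poles. This shows that $\cF$ is Latt\`es, a contradiction.

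Assume now that all $\delta_j=1$. Then each $F:S_j\to S_{j+1}$ is an isometry. Let $v$ be an endpoint of $S_0$, or its only point. Then $v$ is periodic, and its return map $g$ is a M\"obius transformation preserving $\varphi_v$. There are three possibilities.
\begin{itemize}
\item If $g$ is conjugate to $\lambda z$, with $\lambda$ not a root of unity, then $\varphi_v$ is a multiple of $dz^2/z^2$ and $v\notin\partial D$. Both poles are then directions of $S_0$, contrary to the choice of $v$.
\item If $g$ is conjugate to $z+1$, then $\varphi_v$ is a multiple of $dz^2$ and has a pole of order $4$. But $k=1$ at any boundary node of $C_v$, so by Lemma~\ref{parabolic} all poles have order at most $2$.
\item If $g$ has finite order, then $v\notin\partial D$. So $\varphi_v$ has at most one double pole, and its other poles are simple. It therefore has at least three poles, and the same holds along the orbit of $v$. This orbit consists of branch points, so $v\in D$.
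\end{itemize}
Each case is contradictory. Hence $S$ is empty, and $\varphi=0$ by Lemma~\ref{parabolic}.
\end{proof}

\subsection{Raising the precision}\label{s:improve}

\begin{lemma}\label{improve}
If there is a smoothing of the cover with precision $n$, then there is one with precision $n+1$.
\end{lemma}

\begin{proof}
The leading terms of $t^{-n}(\iota_\alpha\circ\iota_\beta^{-1}-\id)$ form a \v{C}ech cocycle, with a class $\theta\in H^1(C,\Theta_0)$. Suppose that $\theta=0$. After refining the cover, write the cocycle as $\eta_\alpha-\eta_\beta$ and lift $\eta_\alpha$ to a section $\tilde\eta_\alpha$ of $\Theta$. The local isomorphisms $\exp(-t^n\tilde\eta_\alpha)\circ\iota_\alpha$ then have precision $n+1$. It remains to change the smoothing so that $\theta=0$.

Let $u\in V_Z\cap(T\setminus D)$ and let $p\in C_u$ be a point which is not special in $C_Z$. Take a fiber coordinate $z$ centered at $p$ and a number $s\in\C$. Cut a small disk around $p$ out of the target family and glue it back by
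$$z\mapsto z+s\,t^n/z.$$
Do the same in the source family at the $d$ preimages of $p$, with the coordinates $z\circ F$. This Schiffer variation gives a new smoothing of the cover. No preimage of $p$ lies in $C_D$. By Lemma~\ref{structure}(3), none lies in a component of $T_Y\setminus T$ attached to $D$. So $\cC$ and $\cC'$ are unchanged near $C_D$.

The preimages lying off $T$ do not affect $\cC'$ modulo $t^{n+1}$. To see this, contract the spheres off $T$ one at a time, starting from the tips. The sphere being contracted has a single node; place it at $\zeta=\infty$. The polar parts of the variation on this sphere are those of a field $\sum b_i(\zeta-p_i)^{-1}\partial_\zeta$. This field vanishes to order at least $3$ at the node. So it extends by zero, as a multiple of $x\partial_x-y\partial_y$, to the rest of the curve, and it trivializes the variation modulo $t^{n+1}$.

It follows that the new smoothing has precision $n$. With a suitable sign convention its class is $\theta+s\theta_p$, where $\theta_p$ is the class of the polar part $z^{-1}\partial_z$ at $p$ minus the corresponding classes at the preimages of $p$ in $C$. By the residue formula for Serre duality,
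$$\langle\theta_p,\varphi\rangle=\frac{\varphi-F_*\varphi}{dz^2}(p),\qquad\varphi\in Q.$$
Proposition~\ref{vanishing} says that no nonzero $\varphi$ annihilates all the $\theta_p$. So they span $H^1(C,\Theta_0)$, and finitely many simultaneous variations make $\theta$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sufficiency}]
The trees $T_Y$ and $T_Z$ prescribe a leading term $ct^m$ for each cross ratio of four points of $Y$ or of $Z$. Write this cross ratio as $ct^m(1+tU)$, with an unknown $U$ in the ring $\C\{t\}$ of convergent power series.

We impose three conditions: the cross ratios come from configurations of $Y$ and $Z$; these configurations are related by a map inducing the portrait; and the cross ratios of $X$ agree in both. After clearing denominators, these are polynomial equations in the unknowns $U$, with coefficients in $\C[t]$. For the second condition, use the expression of the map as a product of cross ratios from Section~\ref{s:systems}.

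A smoothing of the cover solves the first two sets of equations. If it has precision $n$, then $\cC'$ and $\cC$ are isomorphic marked families modulo $t^n$. So it solves the third set modulo $t^{n-N}$, where $N$ depends only on $\cF$. By Lemmas~\ref{first} and~\ref{improve}, the equations are solvable modulo every power of $t$.

By Greenberg's theorem \cite{Gr}, a system of polynomial equations over $\C\{t\}$ which is solvable modulo every power of $t$ has a solution in $\C\{t\}$. For this solution, a M\"obius transformation identifies the two configurations of $X$, and we obtain a realization.
\end{proof}

\section{Consequences and examples}\label{s:consequences}

\subsection{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Statement (1) follows from Proposition~\ref{necessity} and Theorem~\ref{sufficiency}. Statement (2) follows from (1) and Lemma~\ref{saturation}. The last assertion is part of Theorem~\ref{sufficiency}.
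\end{proof}

\begin{proof}[Proof of Theorem~\ref{bare}]
The complex rational maps inducing the portrait, with markings that agree on $X$, form an algebraic subset of $M_{0,Y}\times M_{0,Z}$. A bare system is a limit of such maps when its pair of stable curves lies in the closure of this subset in $\ol M_{0,Y}\times\ol M_{0,Z}$. Every point of the closure is the limit along a germ of an algebraic curve. Hence $\cF_0$ is a limit exactly when one of its plumbings is realizable, and we apply Theorem~\ref{main}. Under the hypothesis of the last assertion, $D$ is empty for every plumbing.
\end{proof}

We now define the maps $\cF^j_u$. For $v\in T$ and $p\in C_v$, choose $z\in Z$ outside the direction $F_v(p)$. Let $s(p)$ be the number of points of $F^{-1}(z)$ in the direction $p$, counted with their weights. For a realization, this is the surplus multiplicity.

Suppose that $u$ is rational and that $u,F(u),\dots,F^j(u)\in T$. For $p\in C_u$ let $m^i(p)$ be the local degree of $F^i_u$ at $p$, and put
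$$s^j(p)=\sum_{i=0}^{j-1}d^{\,j-1-i}\,m^i(p)\,s\big(F_u^i(p)\big).$$
An element of $\P^{2d^j+1}$ is determined by its induced map and the depths of its holes. Identifying $C_u$ with $\P^1$, we define $\cF^j_u$ as follows.
\begin{itemize}
\item If $F^j(u)=u$, the induced map is $F_u^j$ and the depth at $p$ is $s^j(p)$.
\item If $F^j(u)\ne u$, the induced map is constant, equal to the direction from $u$ towards $F^j(u)$. The depth at $p$ is $s^j(p)+m^j(p)$ if $F_u^j(p)$ points towards $u$, and $s^j(p)$ otherwise.
\end{itemize}
By \cite[Sections 2.3--2.5]{KN}, if $f$ realizes $\cF$, then $\cF^j_u$ is the coefficient reduction of $f^j$ at $u$.

\begin{proof}[Proof of Theorem~\ref{iterates}]
Let $\cF$ be saturated, not Latt\`es, and carry a drift. By Theorem~\ref{main} it is realized by a holomorphic family $f_t$. A conjugate of $f_t^j$ converges to $\cF^j_{u_j}$. If these maps are semistable, then $[f_t^j]\to[\cF^j_{u_j}]$ for all $j\le n$, and the tuple lies in $\Gamma_n$.

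Conversely, a point of $\Gamma_n$ is the limit along a germ of an algebraic curve in $\rat_d$. After a finite base change the germ lifts to a map $f\in\L(z)$. By \cite[Theorem C]{Ru}, each $f^j$ has semistable reduction at some type II point $u_j$. The class of this reduction is the $j$-th entry of our point. Choose a finite set $X\subset\P^1(\L)$ whose hull contains all $f^i(u_j)$ with $0\le i\le j\le n$. Let $Z$ be the union of $X$, $f(X)$ and the critical values, and let $Y=f^{-1}(Z)$. By Lemma~\ref{saturation} and Proposition~\ref{necessity}, the resulting system has a saturated extension which is realized by $f$ and carries a drift.
\end{proof}

\subsection{Examples}
The first example has empty finite order locus. The second shows that the drift is a genuine restriction, and the third that the Latt\`es exception is needed.

\begin{example}\label{ex:sum}
Let $g_1,g_2$ have degrees $d_1,d_2\ge2$, and suppose that neither is a flexible Latt\`es map. Let $p_1,p_2$ be fixed points whose multipliers have product $1$. Take finite sets $X_i$ with at least two points. Let $Z_i$ be the union of $X_i$, $g_i(X_i)$ and the critical values of $g_i$, and assume that $p_i\notin Z_i$.

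Join the two spheres at $p_1$ and $p_2$ to form $C_Z$. To form $C_Y$, attach in addition a copy of the opposite sphere at each other preimage of $p_i$, mapped with degree one. The condition on the multipliers says that $F$ preserves the phase of the central node. We obtain a system of degree $d_1+d_2-1$ which is not Latt\`es and has $D=\emptyset$. So there is a holomorphic family of this degree with rescaling limits $g_1$ and $g_2$, in which all orbit relations and local degrees on $X_1\cup X_2$ persist exactly.
\end{example}

\begin{example}
Take a sphere with the identity map and mark $0$ and $\infty$. At distinct points $p_1,\dots,p_r\in\C^*$ attach, as in Example~\ref{ex:sum}, maps $g_i$ of degree at least $2$, each at a fixed point where $g_i(x)=x+x^2+\cdots$. Give the $i$-th node any length $\ell_i$ and any phase $\theta_i\,dx\otimes dz$. Each choice is a saturated system, and $D$ consists of the central vertex with its open edges and legs.

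By (D1) and (D3), the slope of a drift cannot increase at a vertex of valence two. The slope starts at $1$ on each edge coming from a sphere of $g_i$, and it ends nonnegative on each leg. So the central vector field is holomorphic and vanishes at $0$ and $\infty$. It equals $Az\,\partial_z$, which does not vanish at $p_i$, and hence the slope is $1$ along the whole of each edge. By (D3) and Theorem~\ref{main}, the system is realizable if and only if
$$\ell_1=\cdots=\ell_r\qquad\text{and}\qquad p_1\theta_1=\cdots=p_r\theta_r .$$
\end{example}

\begin{example}\label{ex:lattes}
Let $\Lambda$ be the degree $4$ Latt\`es map induced by doubling, and let $X=\{e_1,e_2,e_3,\infty\}=\Lambda^{-1}(\infty)$ be its postcritical set. There are two simple critical points over each $e_i$. Move one of the two critical values at $e_1$ by $t$, and keep the other five fixed. The limit of these covers is a system in which $T$ has a single branch point, with return map $\Lambda$. It is Latt\`es and $D=\emptyset$.

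This system is not realizable. A realization would be obtained from a nearby Latt\`es map by moving that critical value by some small $\epsilon\ne0$. This changes the cross ratio of the four preimages of $\infty$ by $\epsilon(\rho+o(1))$. Here $\rho$ is a nonzero multiple of the residue of $\varphi/\Lambda'$ at the critical point, where $\varphi$ is the quadratic differential with simple poles at $X$. Since $\varphi$ has no zeros, $\rho\ne0$. So the two configurations of $X$ cannot agree.
\end{example}

\begin{thebibliography}{99}

\bibitem{A1} M.~Arfeux, \emph{Approximability of dynamical systems between trees of spheres}, Indiana Univ. Math. J. 65 (2016); arXiv:1408.2118.

\bibitem{A2} M.~Arfeux, \emph{Compactification and trees of spheres covers}, Conform. Geom. Dyn. 21 (2017); arXiv:1408.2117.

\bibitem{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{Compactification of strata of Abelian differentials}, Duke Math. J. 167 (2018).

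\bibitem{BR} M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem{DeM} L.~DeMarco, \emph{The moduli space of quadratic rational maps}, J. Amer. Math. Soc. 20 (2007), 321--355.

\bibitem{DM} L.~DeMarco and C.~McMullen, \emph{Trees and the dynamics of polynomials}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem{DH} A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).

\bibitem{Ep} A.~Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, arXiv:math/9902158.

\bibitem{Go} R.~Gotou, \emph{Chow quotient moduli space of dynamical systems on the projective line and rescaling limits}, arXiv:2609.07668.

\bibitem{Gr} M.~J. Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966), 59--64.

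\bibitem{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).

\bibitem{Ki14} J.~Kiwi, \emph{Puiseux series dynamics of quadratic rational maps}, Israel J. Math. 201 (2014).

\bibitem{Ki15} J.~Kiwi, \emph{Rescaling limits of complex rational maps}, Duke Math. J. 164 (2015).

\bibitem{KN} J.~Kiwi and H.~Nie, \emph{Indeterminacy loci of iterate maps in moduli space}, Indiana Univ. Math. J. 72 (2023), 969--1026.

\bibitem{Kn} F.~Knudsen, \emph{The projectivity of the moduli space of stable curves, II}, Math. Scand. 52 (1983).

\bibitem{Luo} Y.~Luo, \emph{On hyperbolic rational maps with finitely connected Fatou sets}, arXiv:2004.02797.

\bibitem{Ra} R.~Ramadas, \emph{Thurston obstructions and tropical geometry}, arXiv:2402.14421.

\bibitem{RS} R.~Ramadas and R.~Silversmith, \emph{Equations at infinity for critical-orbit-relation families of rational maps}, Exp. Math. 33 (2024).

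\bibitem{RL} J.~Rivera-Letelier, \emph{Dynamique des fonctions rationnelles sur des corps locaux}, Ast\'erisque 287 (2003).

\bibitem{Ru} R.~Rumely, \emph{A new equivariant in nonarchimedean dynamics}, Algebra Number Theory 11 (2017).

\bibitem{Si} J.~H. Silverman, \emph{The space of rational maps on $\P^1$}, Duke Math. J. 94 (1998).

\bibitem{TII} \emph{Type II cycles of non-Archimedean polynomials: realization and applications}, preprint, arXiv:2612.14431.

\end{thebibliography}
\end{document}
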